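\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{ntheorem}
\usepackage{fullpage}
\theoremstyle{plain}
\numberwithin{equation}{section}
{\theorembodyfont{\slshape}
        \newtheorem{thm}[equation]{Theorem}
        \newtheorem{cor}[equation]{Corollary}
        \newtheorem{lem}[equation]{Lemma}
        \newtheorem{prop}[equation]{Proposition}
}
{\theorembodyfont{\rmfamily}
        \newtheorem{defn}[equation]{Definition}
        \newtheorem{rem}[equation]{Remark}
}

\renewcommand{\em}{\sl}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\proof}{{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill} $\Box$ \vspace{1ex} \noindent }

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
        {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}
\makeatother

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
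\newcommand{\OO}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\bb}{\bar{b}}
\newcommand{\Ub}{\bar{U}}
\newcommand{\Zt}{\tilde{Z}}

\begin{document}

\title{The Oort Conjecture over Cyclotomic Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Let $k$ be a perfect field of characteristic $p$. We prove that every cyclic
  branched cover of smooth projective $k$-curves of degree $p^nd$, with
  $p\nmid d$, lifts to characteristic zero over $W(k)[\zeta_{p^n}]$. This is
  the form of the Oort conjecture in which the ring is prescribed, previously
  known for $n\le 2$. The ring cannot be made smaller. Our construction is
  elementary, and it gives a new proof of the Oort conjecture itself.
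\end{abstract}

\section{Introduction}\label{Sintro}

Over which rings can a cyclic cover of curves in characteristic $p$ be lifted
to characteristic zero? We show that it is always enough to adjoin the obvious
roots of unity to the Witt vectors.

Let $k$ be a perfect field of characteristic $p$, for instance a finite field,
and let $G$ be a cyclic group of order $p^nd$ with $p\nmid d$. Our main result
(Theorem \ref{Tmain}) is that \emph{every faithful action of $G$ on $k[[z]]$ by
$k$-automorphisms is the reduction of an action on $W(k)[\zeta_{p^n}][[Z]]$}.
There is no condition on $p$, on $n$, or on the ramification. It follows that
every $G$-Galois cover of smooth projective $k$-curves lifts over
$W(k)[\zeta_{p^n}]$, and that the lift of the base curve can be chosen in
advance. For algebraically closed $k$ the same holds for all Galois covers
whose inertia groups are cyclic of order not divisible by $p^{n+1}$ (Theorem
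\ref{Tglobal}). The result is sharp: for every $p$ and $n$, some actions lift
only over rings whose absolute ramification index is a multiple of that of
$W(k)[\zeta_{p^n}]$, and for odd $p$ only over rings containing $\zeta_{p^n}$
(Proposition \ref{Psharp}).

The \emph{Oort conjecture} (\cite{Oo:la}) asserts that, for algebraically
closed $k$, cyclic covers lift over \emph{some} finite extension of $W(k)$.
Sekiguchi, Oort, and Suwa (\cite{SOS}) proved it for $n=1$, and Green and
Matignon (\cite{GM:lg}) for $n=2$. In both cases the lifts are defined over
$W(k)[\zeta_{p^n}]$, and this ring has long been expected to suffice in
general; see \cite[\S8]{Ob:lc} for the open problems in the subject. The
conjecture was proved for all $n$ by Obus and Wewers (\cite{OW:ce}) and Pop
(\cite{Po:oc}), but their argument does not identify the ring. Obus and Wewers
build a lift one $\ZZ/p$-layer at a time, and at each layer they need a member
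of a rigid-analytic family of covers for which the inverse image of a disk is
a disk. They find it with the maximum principle, an argument developed in
general in \cite{OW:wr}, and it is defined over an unknown finite extension.
Pop's deformation to this case requires a further extension. To our knowledge,
the best general statement so far is that of \cite[Theorem 1.1]{Po:oc}: for
algebraically closed $k$ one can use a ring $W(k)[\pi_\delta]$, where
$\pi_\delta$ is an unspecified algebraic integer depending on a bound $\delta$
for the different. The later work on non-abelian groups with cyclic $p$-Sylow
subgroup (\cite{Ob:go}, \cite{Ha:so}) also allows arbitrary finite extensions.

We too proceed layer by layer, but we write the required cover down. Put
$R_n=W(k)[\zeta_{p^n}]$ and $\lambda=\zeta_p-1$, and suppose the quotient of
degree $p^n$ has been lifted to an automorphism $\sigma$ of $R_n[[Z]]$. The
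next layer will be a disk if it is given by the $p$th root of a
$\zeta_{p^n}$-eigenfunction of $\sigma$ that has a pole of the correct order
and is congruent to a $p$th power $H^p$ modulo $\lambda^p$. The main idea is
to construct $H$ first, as a Lagrange resolvent
\[
   H=\sum_{i=0}^{p^n-1}\zeta_{p^{n+1}}^{-i}\,\sigma^i(b)
\]
formed with a root of unity whose order is $p$ times too large. Then $H^p$ is
an eigenfunction modulo $\lambda^p$ except for one term, which depends only on
the norm of $b$ to the layer below, modulo traces. The previous step of the
induction tells us what this norm should be, and the answer has coefficients
in $R_n$. Modulo traces, the norm is additive and raises coefficients to the
$p$th power. So the only roots we need are $p$th roots of elements of $R_n$
modulo $p$, and these exist in $R_{n+1}$. Sums of the resulting solutions then
realize every possible reduction.

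Several ingredients are classical. The shape $H^p+\lambda^pU$ of a Kummer
equation with good reduction comes from \cite{SOS} and \cite{GM:lg}. The
additivity of the norm modulo traces (cf.\ \cite[V, \S3]{Se:lf}) is used here
much as in the theory of the field of norms (\cite{Wi:cn}). In characteristic
$p$ our procedure becomes Albert's construction of cyclic extensions
(\cite{Al:cf}), of which Saltman (\cite{Sa:mc}) has studied mixed
characteristic versions for Galois extensions of rings. The
Kummer--Artin--Schreier--Witt theory of Sekiguchi and Suwa (\cite{SS:tk}, see
also \cite{DN:ka}) lifts \emph{\'etale} cyclic covers over the cyclotomic
ring; the difficulty in the Oort conjecture is to control the branch locus. We
do not use these theories, nor any result of \cite{OW:ce}, \cite{OW:wr}, or
\cite{Po:oc}.

In \S\ref{Scharp}, we collect what is needed about cyclic extensions of
$k((t))$. In \S\ref{Sdisks}, we give a condition for a Kummer cover of a disk
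to be a disk, and we formulate the induction hypothesis. The resolvent
construction is carried out in \S\ref{Sresolvents}; its outcome is Proposition
\ref{Ppairs}. In \S\ref{Sreduction}, we adjust the reduction of the cover and
complete the induction step. The local and global theorems, and their
sharpness, are proved in \S\ref{Smain}.

\subsection{Notation/Conventions.}

The field $k$ is perfect of characteristic $p>0$, and $p=2$ is allowed. We fix
primitive roots of unity $\zeta_{p^n}$ with $\zeta_{p^{n+1}}^p=\zeta_{p^n}$.
The ring $R_n:=W(k)[\zeta_{p^n}]$ is a complete discrete valuation ring with
residue field $k$. We put $\lambda=\zeta_p-1$. Then $p/\lambda^{p-1}$ is a
unit of $R_1$ with residue $-1$. In particular $p\lambda R_1=\lambda^pR_1$,
and the elements
\begin{equation}\label{Egamma}
   \gamma_i:=\binom{p}{i}\lambda^{i-p} \qquad (1\le i\le p-1)
\end{equation}
lie in $R_1$, with residue $-1$ for $i=1$ and $0$ for $i>1$. A bar denotes
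reduction modulo the maximal ideal of the coefficient ring. In characteristic
$p$ we write $\wp(x)=x^p-x$.

We set $L_0=k((t))$. Let $L/L_0$ be a totally ramified Galois extension with
group $G$ and valuation ring $k[[z]]$, and let $R$ be a complete discrete
valuation ring of characteristic $0$ with residue field $k$. A \emph{lift} of
$L/L_0$ over $R$ is an action of $G$ on $R[[Z]]$ by $R$-automorphisms, together
with a $G$-equivariant $k$-isomorphism $R[[Z]]\otimes_Rk\cong k[[z]]$. We
take $z$ to be the image of $Z$. Every faithful action of a finite group on
$k[[z]]$ by $k$-automorphisms arises from such an extension.

\begin{rem}
Our lifts are compatible in towers (Corollary \ref{Ctower}), but the induction
uses a special property of them. We make no claim about extending an
\emph{arbitrary} lift of a quotient cover, which is Sa\"idi's refinement of
the Oort conjecture (\cite{Sa:fl}; see \cite{Da:rl} for the case of order
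four).
\end{rem}

\section{Cyclic extensions in characteristic $p$}\label{Scharp}

Throughout \S\ref{Scharp}, $L=k((z))$ is a totally ramified cyclic extension
of $L_0$ of degree $M=p^n$, with $n\ge1$. We fix a generator $\sigma$ of its
Galois group and write $\Tr$ for the trace from $L$ to $L_0$. For $f\in L$,
let $\deg f$ be the order of the pole of $f$ in $z$, that is, minus its
valuation. For $e\in L_0$, we define $\deg_te$ in the same way using $t$, so
that $\deg e=M\deg_te$.

\subsection{Ramification breaks.}\label{Sbreaks}

Let $u_1<\dots<u_n$ and $\ell_1<\dots<\ell_n$ be the upper and lower
ramification breaks of $L/L_0$. They are related by
\begin{equation}\label{Eherbrand}
   \ell_1=u_1,\qquad \ell_{i+1}-\ell_i=p^i(u_{i+1}-u_i)
\end{equation}
(\cite[IV, \S3]{Se:lf}). By Artin--Schreier--Witt theory (\cite[Theorem
1.1]{Ga:ls}, applied after extending $k$ to its algebraic closure), $u_1$ is
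prime to $p$, and
\begin{equation}\label{Eschmid}
   u_{i+1}\ge pu_i, \quad\text{with equality if and only if } p\mid u_{i+1}.
\end{equation}
Only the last breaks will matter, and we set
\[
   m=u_n,\qquad \ell=\ell_n,\qquad \ell(j)=\ell+Mj\quad (j\in\ZZ).
\]
By \eqref{Eherbrand}, each $\ell(j)$ is prime to $p$, and
$\ell_i\le p^{i-1}u_i$ for all $i$. Thus
\begin{equation}\label{Ebound}
   p\ell\le Mm.
\end{equation}
The valuation of $dt/dz$ is the exponent of the different of $L/L_0$, which by
Hilbert's formula is
\begin{equation}\label{Edifferent}
   \sum_{i=1}^n(u_i+1)(p^i-p^{i-1})=M(m+1)-(\ell+1).
\end{equation}

For $V\in L$, write $L_V$ for the splitting field of $X^p-X-V$ over $L$. If
$L_V/L$ is ramified, then its break is the least degree of an element of
$V+\wp(L)$. This equals $\deg V$ whenever $\deg V$ is prime to $p$. If moreover
$L_V/L_0$ is cyclic with last upper break $u$, then \eqref{Eherbrand} shows
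that the break of $L_V/L$ is $\ell(u-m)$.

\subsection{Adding a layer.}\label{Salbert}

Call $V\in L$ \emph{admissible} if there is $a\in L$ with $\Tr a=1$ and
$\sigma V-V=\wp(a)$. We recall Albert's description of the cyclic extensions
of degree $pM$ containing $L$.

\begin{lem}[{\cite{Al:cf}}]\label{Lalbert}
\begin{enumerate}
\item If $V$ is admissible, then $L_V/L_0$ is totally ramified and cyclic of
  degree $pM$.
\item Admissible elements exist, and every cyclic extension of $L_0$ of degree
  $pM$ containing $L$ is $L_V$ for some admissible $V$.
\item Any two admissible elements differ by an element of $L_0+\wp(L)$.
\end{enumerate}
\end{lem}

\proof
(i) Let $\wp(\xi)=V$. If $\xi$ were in $L$, then $\sigma\xi-\xi-a$ would lie
in $\FF_p$, and $a$ would have trace $0$. So $[L_V:L]=p$. Extend $\sigma$ by
$\sigma\xi=\xi+a$. Then $\sigma^M\xi=\xi+1$, so $\sigma$ has order $pM$. The
inertia group surjects onto the non-trivial quotient $\Gal(L/L_0)$, so it is
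the whole group.

(ii) If $\Tr a=1$ then $\Tr\wp(a)=0$, and the additive form of Hilbert's
Theorem 90 gives an admissible $V$. Given a cyclic extension of degree $pM$,
extend $\sigma$ to a generator of its group, choose $\xi$ with
$\sigma^M\xi=\xi+1$, and take $V=\wp(\xi)$ and $a=\sigma\xi-\xi$.

(iii) If $V$ and $V'$ correspond to $a$ and $a'$, then $a-a'=\sigma c-c$ for
some $c\in L$, and $V-V'-\wp(c)$ is fixed by $\sigma$.
\Endproof

The construction of \S\ref{Sresolvents} will lead to a homogeneous version of
the admissibility condition. The next lemma reads off the trace of $b$ from
the degree of $U$.

\begin{lem}\label{Lhomog}
Let $b,U\in L$ satisfy
\begin{equation}\label{Ehomog}
   \sigma U-U=b^p-(\Tr b)^{p-1}b,
\end{equation}
and suppose that $\deg U=\ell(j)$ for some $j\in\ZZ$.
\begin{enumerate}
\item If $\Tr b\ne0$, then $j\ge(p-1)m+p\deg_t(\Tr b)$, with equality if and
  only if $p\mid m+j$.
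\item If $\Tr b=0$, then $p\nmid m+j$, and $U=c^p+e$ for some $c\in L$ and
  $e\in L_0$ with $\sigma c-c=b$ and $\deg_te=m+j$.
\end{enumerate}
\end{lem}

\proof
(i) Let $s=\deg_t(\Tr b)$. The element $V=U/(\Tr b)^p$ is admissible, with
$a=b/\Tr b$. Its degree $\ell(j-ps)$ is prime to $p$, so it is the break of
the ramified extension $L_V/L$. Hence the last upper break of $L_V/L_0$ is
$m+j-ps$, and we apply \eqref{Eschmid} to $L_V/L_0$.

(ii) Choose $c$ with $\sigma c-c=b$. By \eqref{Ehomog}, $e:=U-c^p$ lies in
$L_0$. Since $k$ is perfect, we can add an element of $L_0$ to $c$ so that $e$
contains no power $t^i$ with $p\mid i$. Now $de/dz=dU/dz$ has degree
$\ell(j)+1$, because $p\nmid\ell(j)$. So $e\ne0$, and $s:=\deg_te$ is prime to
$p$. By \eqref{Edifferent},
\[
   \deg(de/dz)=M(s+1)-M(m+1)+\ell+1=\ell(s-m)+1.
\]
Therefore $s=m+j$.
\Endproof

\section{Cyclic covers of the open disk}\label{Sdisks}

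In this section, $R$ is a complete discrete valuation ring of characteristic
$0$ with residue field $k$, and $B=R[[Z]]$.

\subsection{Setup.}\label{Ssetup}

Put $\B=B[1/Z]$ and $\B_r=Z^{-r}B$ for $r\in\ZZ$. For $f\in\B$, let $\deg f$
be the order of its pole at $Z=0$, so that $\B_r=\{f\mid\deg f\le r\}$. The
reduction $\bar f\in k((z))$ satisfies $\deg\bar f\le\deg f$. We have
$\deg\bar f=\deg f=r$ exactly when $f\in Z^{-r}B^\times$.

Suppose a finite group $G$ acts on $B$ by $R$-automorphisms, faithfully on
$k[[z]]$. The reduction of $T=\prod_{g\in G}g(Z)$ vanishes to order $|G|$, so
by Weierstrass division $B$ is free of rank $|G|$ over $R[[T]]$. As $R[[T]]$
is normal, it equals $B^G$. In the same way its reduction is $k[[z]]^G$. If
$G$ preserves the ideal $ZB$, then $G$ acts on $\B$ and preserves degrees,
$T\in Z^{|G|}B^\times$, and $\B^G=R[[T]][1/T]$.

\subsection{Kummer covers that are disks.}\label{Skummer}

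The following is a variant of the Kummer equations of \cite{SOS} and
\cite{GM:lg}. The direct proof shows that no extension of $R$ is needed.

\begin{lem}\label{Lkummer}
Assume $R\supseteq R_1$. Let $r>0$ be prime to $p$, and let $H,U\in\B$ satisfy
\[
   \bar H=1,\qquad p\deg H<r,\qquad \deg U=\deg\Ub=r.
\]
Let $y$ be a $p$th root of $H^p+\lambda^pU$, let $w=(y-H)/\lambda$, and let
$C$ be the integral closure of $B$ in $\Frac(B)(y)$. Then $C$ is free of rank
$p$ over $B$, and $C=R[[\Zt]]$ for an element $\Zt$ such that
$Z\in\Zt^pC^\times$ and $w\in\Zt^{-r}C^\times$. The fraction field of
$C\otimes_Rk$ is generated over $k((z))$ by $\bar w$, and $\wp(\bar w)=\Ub$.
\end{lem}

\proof
With $\gamma_i$ as in \eqref{Egamma}, we have
\begin{equation}\label{Ew}
   w^p+\sum_{i=1}^{p-1}\gamma_iH^{p-i}w^i=U.
\end{equation}
This equation reduces to $X^p-X=\Ub$, which is irreducible because
$p\nmid r$. Since $\B$ is normal, $\Frac(B)(y)$ is a Galois extension of
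$\Frac(B)$ of degree $p$, and the norm of $w$ is $\pm U$.

Multiply \eqref{Ew} by $Z^r$. We obtain a monic equation for $Z^{r/p}w$ whose
coefficients $\gamma_i(Z^{r/p}H)^{p-i}$ lie in $B[Z^{1/p}]$ and whose constant
term $-Z^rU$ is a unit. So $Z^{r/p}w$ and its inverse are integral over $B$,
and $Z^rw^p\in C^\times$. Choose integers with $p\alpha-r\beta=1$ and put
$\Zt=Z^\alpha w^\beta$. Then $\Zt^p=Z(Z^rw^p)^\beta\in ZC^\times$. Hence
$\Zt\in C$, and $w\Zt^r\in C^\times$ because its $p$th power is a unit.

All conjugates of $\Zt$ lie in the radical of $ZC$, so the non-leading
coefficients of its characteristic polynomial lie in the prime ideal $ZB$. The
constant term is $\pm Z(Z^rU)^\beta\in ZB^\times$. This polynomial is
therefore Eisenstein at $Z$. It follows that $B[\Zt]$ is a complete local ring
of dimension two, free of rank $p$ over $B$, whose maximal ideal is generated
by $\Zt$ and a uniformizer of $R$. Thus $B[\Zt]=R[[\Zt]]$, which is normal and
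so equals $C$. The last assertion follows by reducing \eqref{Ew}.
\Endproof

\subsection{Standard lifts.}\label{Sstandard}

We now name the lifts that our induction produces.

\begin{defn}\label{Dstandard}
Let $L/L_0$, $M=p^n$, and $\ell$ be as in \S\ref{Scharp}, and let
$R\supseteq R_n$. A lift $B=R[[Z]]$ of $L/L_0$ is \emph{standard} if the Galois
group preserves $ZB$, and if there are a generator $\sigma$ and elements
$h,w\in\B$ such that
\begin{enumerate}
\item $h$ is fixed by $\sigma^{M/p}$, and $\bar h=1$, and $\deg h<\ell$;
\item $\deg w=\deg\bar w=\ell$;
\item $y:=h+\lambda w$ satisfies $\sigma y=\zeta_My$.
\end{enumerate}
\end{defn}

\begin{cor}\label{Cnext}
Let $L/L_0$ be totally ramified and cyclic of degree $M=p^n$, where now
$n\ge0$. Let $B$ be a lift over $R\supseteq R_{n+1}$ on which a generator
$\sigma$ preserves $ZB$. Let $H$, $U$, and $C$ be as in Lemma \ref{Lkummer},
and assume that $\Theta=H^p+\lambda^pU$ satisfies
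$\sigma\Theta=\zeta_M\Theta$. Then $\sigma$ extends to $C$ and makes $C$ a
standard lift of $L_{\Ub}/L_0$.
\end{cor}

\proof
Extend $\sigma$ by $\sigma y=\zeta_{pM}y$. It preserves $C$ and the radical
$\Zt C$ of $ZC$. We have $\sigma^My=\zeta_py$, so $\sigma$ has order $pM$ and
$\sigma^Mw=w+y$. Since $\bar y=1$, the reduction of $\sigma$ also has order
$pM$, and it generates $\Gal(L_{\Ub}/L_0)$. The last lower break of this
extension is $r$. The degrees of $H$ and $w$ with respect to $\Zt$ are
$p\deg H<r$ and $r$, and $w\in\Zt^{-r}C^\times$. So Definition
\ref{Dstandard} is satisfied with $h=H$.
\Endproof

\begin{cor}\label{Cbase}
Every ramified $\ZZ/p$-extension of $L_0$ has a standard lift over $R_1$.
\end{cor}

\proof
The extension is given by $\wp(X)=e$, with $r=\deg_te$ positive and prime to
$p$. Apply Corollary \ref{Cnext} with $n=0$, with $H=1$, and with $U$ a lift
of $e$ of degree $r$.
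\Endproof

\section{Resolvents}\label{Sresolvents}

In \S\ref{Sresolvents} and \S\ref{Sreduction}, we use the notation of
\S\ref{Scharp} and fix a standard lift of $L/L_0$ over $R_n$, with $\sigma$,
$h$, $w$, and $y$ as in Definition \ref{Dstandard}. We extend scalars to
\[
   R:=R_{n+1}
\]
and write $B=R[[Z]]$ for the result. It will be important that $\sigma$ and
$h$ are defined over $R_n$.

Put $q=\zeta_{pM}$ and $\zeta=q^p=\zeta_M$, so that $q^M=\zeta^{M/p}=\zeta_p$.
Let $\tau=\sigma^{M/p}$, and write $\Nm_\tau$ and $\Tr_\tau$ for the norm and
trace under the group $\langle\tau\rangle$ of order $p$. By \S\ref{Ssetup},
$B^\tau=R[[Z']]$ with $Z'=\Nm_\tau Z\in Z^pB^\times$, and
$A:=B^\sigma=R[[T]]$ with $T\in Z^MB^\times$. Let
\[
   E=\{f\in\B\mid\sigma f=\zeta f\}.
\]
This is an $A[1/T]$-module containing $y$. In view of Corollary \ref{Cnext},
we are looking for elements of $E$ that are $p$th powers modulo $\lambda^p$.

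\subsection{The $p$th power of a resolvent.}\label{Spower}

For $f\in\B$, define
\[
   \rho_q(f)=\sum_{i=0}^{M-1}q^{-i}\sigma^if,\qquad
   \rho(f)=\sum_{i=0}^{M-1}\zeta^{-i}\sigma^if,\qquad
   \rho'(f)=\sum_{i=0}^{M/p-1}\zeta^{-i}\sigma^if.
\]
These maps are $A[1/T]$-linear and preserve each $\B_r$. The map $\rho$ takes
values in $E$. The reduction of $\rho_q(f)$ is $\Tr\bar f$, and from
$q^M=\zeta_p$ we get
\begin{equation}\label{Eeigen}
   \sigma\rho_q(f)=q\,\rho_q(f)-q\zeta_p^{-1}\lambda f.
\end{equation}
Since $\rho(f)=\rho'\bigl(\sum_{a=0}^{p-1}\zeta_p^{-a}\tau^af\bigr)$, we also
have
\begin{equation}\label{Etrace}
   \rho'(\Tr_\tau f)\in E+\lambda\B_r\qquad\text{for all }f\in\B_r.
\end{equation}

\begin{lem}\label{Lpower}
Let $\epsilon=(p-1)!\,q^{-M(p-1)/2}\in R^\times$. For every $b\in\B_r$,
\[
   \rho_q(b)^p\equiv p\epsilon\,\rho'(\Nm_\tau b)\pmod{E+\lambda^p\B_{pr}}.
\]
\end{lem}

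\proof
Put $x_i=q^{-i}\sigma^ib$ for $0\le i<M$. The operator $q^{-1}\sigma$ sends
$x_i$ to $x_{i+1}$ for $i<M-1$, and $x_{M-1}$ to $\zeta_p^{-1}x_0$. Let
$\ZZ/M$ act on the monomials of degree $p$ in indeterminates
$X_0,\dots,X_{M-1}$ by shifting indices cyclically. If $\mu$ is such a
monomial, then $\zeta^{-1}\sigma$ sends $\mu(x)\in\B_{pr}$ to the value of the
shifted monomial, multiplied by a power of $\zeta_p$. Hence the sum of the
values over the orbit of $\mu$ is congruent modulo $\lambda\B_{pr}$ to
$\rho(\mu(x))$ if the orbit has length $M$, and to $\rho'(\mu(x))$ if it has
length $M/p$.

Now expand $(x_0+\dots+x_{M-1})^p$. The pure $p$th powers add up to
$\rho(b^p)\in E$. The coefficients of the other monomials are divisible by $p$
and constant on orbits. So each of their orbits of length $M$ contributes an
element of $E+p\lambda\B_{pr}=E+\lambda^p\B_{pr}$. A monomial with non-trivial
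stabilizer is fixed by the shift by $M/p$, and so it is a shift of
$\mu_0=\prod_{a=0}^{p-1}X_{aM/p}$. The orbit of $\mu_0$ has length $M/p$, its
coefficient is $p!$, and $\mu_0(x)=q^{-M(p-1)/2}\Nm_\tau b$. This gives the
stated term.
\Endproof

\subsection{Norms modulo traces.}\label{Snorms}

The next lemma explains why the cyclotomic tower is large enough.

\begin{lem}\label{Lnorm}
Let $c\in\B_{pr}$ be fixed by $\tau$ and have coefficients in $R_n$. Then
there is $b\in\B_r$ such that
\[
   \Nm_\tau b\equiv c\pmod{\Tr_\tau(\B_{pr})+\lambda\B_{pr}}.
\]
\end{lem}

\proof
The ring $R_n/pR_n$ is generated by $k$ and $\zeta=q^p$. As $k$ is perfect,
every element of $R_n$ is a $p$th power in $R/pR$. By \S\ref{Ssetup}, applied
over $R_n$, we can write $c=\sum_{i\ge-r}c_i(Z')^i$ with $c_i\in R_n$. Choose
$b_i\in R$ with $b_i^p\equiv c_i\pmod p$, and put $b=\sum_{i\ge-r}b_iZ^i$.
Then
\[
   \Nm_\tau b=\sum_{(i_0,\dots,i_{p-1})}\ \prod_{a=0}^{p-1}b_{i_a}(\tau^aZ)^{i_a},
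\]
where the sum converges $Z$-adically in $\B_{pr}$. The constant tuples
contribute $\sum b_i^p(Z')^i$, which is congruent to $c$ modulo $p\B_{pr}$.
The automorphism $\tau$ permutes the remaining terms by shifting the tuples
cyclically, and all orbits of non-constant tuples have length $p$. So these
terms add up to $\Tr_\tau f$, where $f\in\B_{pr}$ is the sum over a set of
orbit representatives.
\Endproof

The norms that we need are supplied by the induction hypothesis.

\begin{lem}\label{Lprevious}
There is an element $c_0\in\B$, fixed by $\tau$ and with coefficients in
$R_n$, such that $\deg c_0<\ell$ and $\rho'(c_0)=h$.
\end{lem}

\proof
Put $c_0=\zeta_p(\zeta^{-1}\sigma w-w)$, which has coefficients in $R_n$.
Since $\sigma y=\zeta y$, we have $\lambda c_0=\zeta_p(h-\zeta^{-1}\sigma h)$.
Thus $c_0$ is fixed by $\tau$, and $\deg c_0\le\deg h<\ell$. The sum defining
$\rho'(\lambda c_0)$ telescopes to $\zeta_p(h-\zeta_p^{-1}\tau h)=\lambda h$.
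\Endproof

\subsection{Pairs.}\label{Spairs}

We now combine the three lemmas above.

\begin{defn}\label{Dpair}
Let $j\in\ZZ$. A \emph{pair of level $j$} consists of elements $b,U\in\B$ with
\[
   \rho_q(b)^p+\lambda^pU\in E,\qquad p\deg b<\ell(j),\qquad \deg U\le\ell(j).
\]
It is \emph{sharp} if $\deg\Ub=\ell(j)$. Its \emph{trace} is $\Tr\bb\in L_0$,
the reduction of $\rho_q(b)$.
\end{defn}

A pair of level $j$ is also a pair of every higher level.

\begin{prop}\label{Ppairs}
There is a sharp pair of level $j$ for every $j\in\ZZ$.
\end{prop}

\proof
Let $c=T^{-j}c_0$, with $c_0$ as in Lemma \ref{Lprevious}. This is a non-zero
element fixed by $\tau$, so $\deg c=pr$ for an integer $r$, and
$pr<\ell(j)$. Choose $b\in\B_r$ as in Lemma \ref{Lnorm}. Using \eqref{Etrace}
and the fact that $T^{-j}y\in E$, we find
\[
   \rho'(\Nm_\tau b)\equiv\rho'(c)=T^{-j}h\equiv-\lambda T^{-j}w
   \pmod{E+\lambda\B_{pr}}.
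\]
By Lemma \ref{Lpower}, there is $f\in\B_{pr}$ such that
$\rho_q(b)^p+\lambda^pU\in E$, where
\[
   U=\frac{p\epsilon}{\lambda^{p-1}}\,T^{-j}w+f.
\]
The first summand lies in $Z^{-\ell(j)}B^\times$, and the second has smaller
degree. Hence $\deg U=\deg\Ub=\ell(j)$.
\Endproof

\begin{rem}
Here is the smallest case. Take $p=2$ and $n=1$, with $Z=1/w$,
$\sigma w=1-w$, $h=1$, and $y=1-2w$. Then $x=w^2-w$ is invariant, and
$y^2=1+4x$. For $b=w$ and $q=i=\sqrt{-1}$, one computes
$\rho_q(b)^2=-y+2ix$, and so
\[
   \rho_q(b)^2-4ixw=-y(1-2ix)\in E.
\]
Thus $(w,-ixw)$ is a sharp pair of level $1$ and trace $1$. It yields the
$\ZZ/4$-cover $Y^4=(1+4x)(1-2ix)^2$, whose reduction has upper breaks $1$ and
$2$.
\end{rem}

\begin{lem}\label{Lreduce}
If $(b,U)$ is a pair, then $\bb$ and $\Ub$ satisfy \eqref{Ehomog}. In
particular, if the pair has trace $1$, then $\Ub$ is admissible.
\end{lem}

\proof
Let $H=\rho_q(b)$ and $b'=-q\zeta_p^{-1}b$, so that $\sigma H=qH+\lambda b'$
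by \eqref{Eeigen}. Expanding the equation
$\sigma(H^p+\lambda^pU)=\zeta(H^p+\lambda^pU)$ and dividing by $\lambda^p$
gives
\[
   \sigma U-\zeta U=-(b')^p-\sum_{i=1}^{p-1}\gamma_i(qH)^{p-i}(b')^i.
\]
Now reduce, noting that $b'$ and $H$ reduce to $-\bb$ and $\Tr\bb$.
\Endproof

Pairs can be multiplied by invariant functions and added, as follows.

\begin{lem}\label{Loperations}
Let $(b_1,U_1)$ be a pair of level $j_1$.
\begin{enumerate}
\item If $g\in T^{-s}A$, then $(gb_1,g^pU_1)$ is a pair of level $j_1+ps$.
\item If $g\in T^{-j_1}A$, then $(b_1,U_1+gy)$ is a pair of level $j_1$.
\item If $(b_2,U_2)$ is a pair of level $j_2\le j_1$, then there is $S\in\B$
  with
  \[
     p\deg S<(p-1)\ell(j_1)+\ell(j_2)
  \]
  such that $(b_1+b_2,\,U_1+U_2+S)$ is a pair of level $j_1$.
\end{enumerate}
\end{lem}

\proof
Parts (i) and (ii) are immediate, since $\rho_q$ is $A[1/T]$-linear, $y\in E$,
and $\deg y\le\ell$.

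For (iii), let $H_\nu=\rho_q(b_\nu)$, and let $r_\nu$ be the largest integer
with $pr_\nu<\ell(j_\nu)$, for $\nu=1,2$. Put $r=(p-1)r_1+r_2$. Fix $i$ with
$0<i<p$, and let $D=H_1^{i-1}H_2^{p-i}$. As $r_2\le r_1$, we have
$D\in\B_{r-r_1}$, and \eqref{Eeigen} shows that
$\sigma^aD\equiv q^{(p-1)a}D\pmod{\lambda\B_{r-r_1}}$ for all $a\ge0$.
Therefore
\[
   \rho(b_1D)\equiv\rho_q(b_1)D=H_1^iH_2^{p-i}\pmod{\lambda\B_r},
\]
and so $H_1^iH_2^{p-i}\in E+\lambda\B_r$. The binomial coefficients
$\binom pi$ are divisible by $p$, so there is $S\in\B_r$ with
\[
   (H_1+H_2)^p+\lambda^pS\equiv H_1^p+H_2^p\pmod E.
\]
This $S$ satisfies the stated bound, and in particular $\deg S<\ell(j_1)$.
\Endproof

\section{Prescribing the reduction}\label{Sreduction}

We keep the notation of \S\ref{Sresolvents}. A pair $(b,U)$ of trace $1$
determines a cyclic extension $L_{\Ub}/L_0$ of degree $pM$. Our goal is to
obtain every such extension in this way, from a pair whose level is as small
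as the ramification allows.

\subsection{Pairs of trace one and zero.}\label{Strace}

We start with one pair of trace $1$ and will correct it by pairs of trace $0$.

\begin{prop}\label{Ptrace}
\begin{enumerate}
\item There is a pair of level $(p-1)m$ and trace $1$.
\item If $p\nmid m+j$, there is a sharp pair of level $j$ and trace $0$.
\end{enumerate}
\end{prop}

\proof
By Lemma \ref{Lreduce}, we may apply Lemma \ref{Lhomog} to the reduction of
any sharp pair.

(i) Take a sharp pair of level $j=(p-1)m$ (Proposition \ref{Ppairs}). As
$p\mid m+j$, Lemma \ref{Lhomog}(ii) shows that its trace is non-zero, and then
Lemma \ref{Lhomog}(i) shows that the trace is a unit of $k[[t]]$. Apply Lemma
\ref{Loperations}(i), with $g\in A$ a lift of the inverse of this unit. Call
the resulting pair $(b_0,U_0)$.

(ii) Take a sharp pair $(b,U)$ of level $j$. If its trace is non-zero, put
$s=\deg_t(\Tr\bb)$ and choose $g\in T^{-s}A$ reducing to $-\Tr\bb$. The pair
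$(gb_0,g^pU_0)$ has trace $-\Tr\bb$ and level $(p-1)m+ps$. This level is less
than $j$, by Lemma \ref{Lhomog}(i). Adding it to $(b,U)$ by Lemma
\ref{Loperations}(iii), we get a pair of level $j$ and trace $0$. It is still
sharp, because $g^pU_0$ and $S$ have degree less than $\ell(j)$.
\Endproof

\subsection{The induction step.}\label{Sinduction}

Let $L'\supset L$ be a cyclic extension of $L_0$ of degree $pM$. By Lemma
\ref{Lalbert}, it is totally ramified and equals $L_V$ for an admissible $V$.
Let $u$ be its last upper break, and put $J=u-m$. Then $J\ge(p-1)m$ by
\eqref{Eschmid}, and the break of $L'/L$ is $\ell(J)$.

\begin{prop}\label{Pmatch}
There is a pair $(b,U)$ of level $J$ and trace $1$ with
$\Ub\equiv V\pmod{\wp(L)}$.
\end{prop}

\proof
Consider triples $(b,U,e)$, where $(b,U)$ is a pair of level $J$ and trace
$1$, and $e\in L_0$ satisfies
\[
   \Ub\equiv V+e\pmod{\wp(L)}.
\]
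Such triples exist, by Proposition \ref{Ptrace}(i) and Lemmas \ref{Lreduce}
and \ref{Lalbert}(iii). Suppose we have one with $\deg_te\le J$. Lift $e$ to
$g\in T^{-J}A$. Since $\bar y=1$, the pair $(b,U-gy)$ of Lemma
\ref{Loperations}(ii) is then as required. So it suffices to show that a
triple with $s:=\deg_te>J$ can be replaced by one with $\deg_te<s$.

If $p\mid s$, we subtract from $e$ an element $\wp(\beta t^{-s/p})$ with
suitable $\beta\in k$. Assume then that $p\nmid s$. The extension of $L_0$
defined by $\wp(X)=e$ has break $s$, and it lies in the compositum
$L_{\Ub}L_V$. The upper breaks of $L_{\Ub}/L_0$ are at most $u$, because
$\deg\Ub\le\ell(J)$, and the same is true for $L_V/L_0$. The upper numbering
is compatible with quotients, so the upper breaks of the compositum are at
most $u$ as well. Hence $s\le u$, that is, $j:=s-m\le J$.

By Proposition \ref{Ptrace}(ii), there is a sharp pair $(b',U')$ of level $j$
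and trace $0$. By Lemma \ref{Lhomog}(ii),
\[
   \Ub'=c^p+e',\qquad \sigma c-c=\bb',\qquad e'\in L_0,\qquad \deg_te'=s.
\]
Replacing $(b',U')$ by $(\alpha b',\alpha^pU')$ with $\alpha\in R^\times$
multiplies $c$ by $\bar\alpha$ and $e'$ by $\bar\alpha^p$. As $k$ is perfect,
we may assume that $\deg_t(e+e')<s$. Lemma \ref{Loperations}(iii) now gives a
pair $(b+b',U'')$ of level $J$ and trace $1$, where $U''=U+U'+S$. With
$e''=c+\bar S$, we have
\[
   \Ub''=\Ub+\wp(c)+e'+e''\equiv V+(e+e'+e'')\pmod{\wp(L)}.
\]
It remains to check that $e''\in L_0$ and $\deg_te''<s$.

Applying Lemma \ref{Lreduce} to the three pairs, we find
\[
   \sigma\bar S-\bar S=\wp(\bb+\bb')-\wp(\bb)-(\bb')^p=-\bb'.
\]
So $e''$ is fixed by $\sigma$. Next, \eqref{Ebound} gives
$\deg\Ub'=\ell+M(s-m)<Ms=\deg e'$. Thus $p\deg c=Ms$, and $\deg c<Ms$ because
$s>0$. Finally, by \eqref{Ebound} and the assumption $s>J$,
\[
   p\deg\bar S<(p-1)\ell(J)+\ell(s-m)=(p\ell-Mm)+M\bigl((p-1)J+s\bigr)<pMs.
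\]
Therefore $\deg e''<Ms$, which means that $\deg_te''<s$.
\Endproof

\begin{cor}\label{Cstep}
There is a standard lift $C$ of $L'/L_0$ over $R_{n+1}$ whose ring of
invariants under the subgroup of order $p$ is $B$.
\end{cor}

\proof
Take $(b,U)$ as in Proposition \ref{Pmatch}. Then $L_{\Ub}=L'$, so $\deg\Ub$
is at least the break $\ell(J)$ of $L'/L$. Since $\deg U\le\ell(J)$, we get
$\deg U=\deg\Ub=\ell(J)$. The element $H=\rho_q(b)$ satisfies $\bar H=1$ and
$p\deg H<\ell(J)$, and $H^p+\lambda^pU\in E$. We conclude by Corollary
\ref{Cnext}, with $r=\ell(J)$.
\Endproof

\section{The main result}\label{Smain}

\subsection{Local lifts.}\label{Slocal}

We can now prove the result announced in the introduction.

\begin{thm}\label{Tmain}
Let $k$ be a perfect field of characteristic $p$, and let $G$ be a cyclic
group of order $p^nd$ with $p\nmid d$. Then every totally ramified
$G$-extension $L/k((t))$ lifts over $W(k)[\zeta_{p^n}]$. If $d=1$ and
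$n\ge1$, the lift can be taken to be standard.
\end{thm}

\proof
For $d=1$, use induction on $n$. The case $n=0$ is trivial, the case $n=1$ is
Corollary \ref{Cbase}, and Corollary \ref{Cstep} passes from $n$ to $n+1$.

In general, $L$ is the compositum of a cyclic extension $L'$ of degree
$M=p^n$ and a tame one of degree $d$. So $k$, and hence $W(k)$, contains the
$d$th roots of unity, and we may choose $t$ so that $L=L'(t^{1/d})$. Let
$B=R_n[[Z]]$ be the lift of $L'/L_0$ just constructed, with ring of invariants
$R_n[[T]]$. After multiplying $T$ by a unit, we may assume that $T$ reduces to
$t$. We have $T=Z^Mv$ with $v\in B^\times$. Let $\theta$ be a $d$th root of
$T$, choose integers with $\alpha M+\beta d=1$, and put
$Z_1=\theta^\alpha Z^\beta$. Then $Z_1^d=Zv^\alpha$ is a parameter of $B$. So
$B[Z_1]=R_n[[Z_1]]$, and this ring is the integral closure of $B$ in
$\Frac(B)(\theta)$. That field is Galois over $\Frac(R_n[[T]])$ with group
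$\ZZ/M\times\mu_d$. The fraction field of the reduction of $R_n[[Z_1]]$ has
degree $d$ over $L'$ and contains $\bar\theta=t^{1/d}$. Thus it is $L$, and
$\ZZ/M\times\mu_d$ acts on it as $\Gal(L/L_0)$.
\Endproof

The proof gives the lifts of all layers of a tower at once.

\begin{cor}\label{Ctower}
Let $L_\infty/L_0$ be a totally ramified $\ZZ_p$-extension, and let $L_n$ be
its layer of degree $p^n$. There are lifts $B_n$ of $L_n/L_0$ over
$W(k)[\zeta_{p^n}]$, for all $n\ge1$, such that
$B_{n+1}^{\ZZ/p}=B_n\otimes_{R_n}R_{n+1}$ equivariantly.
\end{cor}

\proof
Start with Corollary \ref{Cbase} and apply Corollary \ref{Cstep} repeatedly.
\Endproof

In characteristic $0$, a power series $Z+a_2Z^2+\cdots$ that has finite order
under composition is the identity. So if an automorphism of order $p^n$ of the
open disk has a fixed point, its derivative there is a primitive $p^n$th root
of unity. We use this in the next corollary and in \S\ref{Ssharp}.

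\begin{cor}\label{Cseries}
Every power series in $zk[[z]]$ of order $p^n$ under composition is the
reduction of a power series
$\zeta_{p^n}Z+a_2Z^2+\cdots\in W(k)[\zeta_{p^n}][[Z]]$ of order $p^n$. In
particular, every element of order $p^n$ in the Nottingham group over $\FF_p$
lifts to one over $\ZZ_p[\zeta_{p^n}]$.
\end{cor}

\proof
Take a standard lift of the corresponding extension, and multiply $Z$ by a
unit so that it reduces to the given $z$. The linear coefficient of the lifted
series is a primitive $p^n$th root of unity. Applying an automorphism of $R_n$
over $W(k)$ to all coefficients, we can make it equal to $\zeta_{p^n}$.
\Endproof

\subsection{Covers of curves.}\label{Sglobal}

For algebraically closed $k$, the passage from local to global lifts is the
well-known local-global principle (\cite{Ga:pr}, \cite{GM:lg}, \cite{BM:df}).
We include the argument, since over a perfect field one must also take care of
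residue field extensions. Recall that every smooth projective $k$-curve lifts
over $W(k)$ (\cite[III, Corollaire 7.4]{SGA1}).

\begin{thm}\label{Tglobal}
Let $k$ be a perfect field of characteristic $p$, let $G$ be a finite group,
and let $f\colon Y\to X$ be a $G$-Galois branched cover of smooth, projective,
connected $k$-curves. Assume that every inertia group is cyclic, of order not
divisible by $p^{n+1}$, and central in its decomposition group. Let $X_R$ be
any smooth projective lift of $X$ over $R=W(k)[\zeta_{p^n}]$. Then there is a
smooth projective $R$-curve $Y_R$ with an action of $G$ such that
$Y_R/G=X_R$, and such that the special fiber of $Y_R\to X_R$ is $f$.

The centrality condition is automatic if $G$ is abelian or if $k$ is
algebraically closed.
\end{thm}

\proof
Let $x$ be a branch point, with residue field $k'$, and put
$R'=W(k')[\zeta_{p^n}]$. Then $\hat{\OO}_{X_R,x}\cong R'[[T]]$, with reduction
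$\hat{\OO}_{X,x}=k'[[t]]$. We first lift the restriction of $f$ to
$\Spec k'[[t]]$ to a finite flat $R'[[T]]$-scheme with $G$-action.

Let $\Gamma$ and $\Gamma_0$ be the absolute Galois groups of $k'((t))$ and
$k'$. The projection $\pi\colon\Gamma\to\Gamma_0$ has a continuous homomorphic
section $s$. Indeed, a compatible system of prime-to-$p$ roots of $t$ gives a
section into the tame quotient of $\Gamma$, and this lifts to $\Gamma$ because
wild inertia is pro-$p$ and $\Gamma_0$ has $p$-cohomological dimension at most
$1$ (\cite[I, \S3.4 and II, \S2.2]{Se:gc}). Over $k'((t))$, the cover is given
by a homomorphism $\chi\colon\Gamma\to G$, whose image $D$ is a decomposition
group. Let $I\subseteq D$ be the inertia group, and put
$\chi_0=\chi\circ s\circ\pi$. Since $I$ is central in $D$, the map
$\chi_1=\chi\chi_0^{-1}$ is a homomorphism $\Gamma\to I$. It agrees with
$\chi$ on inertia, so it defines a totally ramified $I$-extension of
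$k'((t))$. By Theorem \ref{Tmain}, this has a lift $B$ over $R'$, and we
identify $B^I$ with $R'[[T]]$ compatibly with the reductions.

Form the induced $G$-scheme $G\times^I\Spec B$. As $D$ centralizes $I$, it
acts on this scheme by right translation on $G$, commuting with the action of
$G$. Twist the scheme by the finite \'etale $D$-torsor over $R'$ defined by
$\chi_0$. The result $\mathcal{Y}_x$ is finite and flat over $R'[[T]]$. Its
special fiber is normal, and over $k'((t))$ it is the $G$-torsor defined by
$\chi_1\chi_0=\chi$. So $\mathcal{Y}_x$ is the desired local lift.

Let $\m$ be the maximal ideal of $R$, and let $X_i=X_R\otimes_RR/\m^i$. Away
from the branch points, $f$ is an \'etale $G$-torsor, so it lifts uniquely to
the corresponding open subscheme of $X_i$. For each branch point $x$, this
lift and $\mathcal{Y}_x$ restrict to $G$-torsors over $(R'/\m^iR')((T))$ with
the same reduction, so there is a unique isomorphism between them that reduces
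to the identity. By formal gluing (\cite[Tag 05E5]{Stacks}), we obtain a
compatible system of finite flat $X_i$-schemes with $G$-action. By
Grothendieck's existence theorem, it comes from a finite flat morphism
$Y_R\to X_R$ with $G$-action. The curve $Y_R$ is projective and flat over $R$
with smooth special fiber, so it is smooth. Lastly, $Y_R/G\to X_R$ is finite
and birational, and so it is an isomorphism because $X_R$ is normal.
\Endproof

\subsection{Sharpness.}\label{Ssharp}

The absolute ramification index of $W(k)[\zeta_{p^n}]$ is $p^{n-1}(p-1)$. We
close by checking that Theorem \ref{Tmain} fails for any less ramified ring.

\begin{prop}\label{Psharp}
For every $n\ge1$, there is a totally ramified $\ZZ/p^n$-extension of $k((t))$
with the following property. If it lifts over $R$, then the absolute
ramification index of $R$ is divisible by $p^{n-1}(p-1)$, and if $p$ is odd,
then $R$ contains a primitive $p^n$th root of unity.
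\end{prop}

\proof
Let $u_1=p^2-p-2$ if $p$ is odd, and $u_1=1$ if $p=2$. As $u_1$ is positive
and prime to $p$, Lemma \ref{Lalbert} gives a $\ZZ/p^n$-extension with first
break $u_1$. Suppose a generator of its group lifts to an automorphism
$\sigma$ of $R[[Z]]$, and let $K=\Frac(R)$. The series $\sigma(Z)-Z$ has
Weierstrass degree $u_1+1$. At each of its zeros in the open unit disk over
$\bar K$, the derivative of $\sigma(Z)$ is a primitive $p^n$th root of unity.
In particular, the zeros are simple, and there are $u_1+1$ of them.

Taking the derivative is a $\Gal(\bar K/K)$-equivariant map from the set of
zeros to the set of primitive $p^n$th roots of unity. Every orbit in the
target has $[K(\zeta_{p^n}):K]$ elements, so this degree divides $u_1+1$. It
also divides $p^{n-1}(p-1)$. For odd $p$ these two numbers are coprime, and so
$\zeta_{p^n}\in R$.

Now let $p=2$, where we may assume $n\ge2$, and normalize the valuation so
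that $2$ has valuation $1$. Write $\sigma(Z)-Z$ as a unit times $Z^2+aZ+b$,
with $a,b\in R$. If $x$ is a root, then $2x+a$ has the same valuation as
$\zeta_{2^n}-1$, namely $2^{1-n}<1$. Hence $a\in R$ has valuation $2^{1-n}$.
\Endproof

\end{document}
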